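\documentclass[a4paper]{article}

\title{An unsolvable coset problem for the Hilden group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Braid}[1]{\mathbf{B}_{#1}}
\newcommand{\PureBraid}[1]{\mathbf{P}_{#1}}
\newcommand{\Hilden}[1]{\mathbf{H}_{#1}}
\newcommand{\PureHilden}[1]{\mathbf{P\!H}_{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\maketitle

\begin{abstract}
Trivial tangles correspond to cosets of the Hilden group in the braid
group. Two cosets describe a link as a plat, and three suitably
related cosets describe a surface in the 4-sphere.

We show that there is no algorithm to decide whether two such triples
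differ by a braid, even if one of them is a fixed description of an
unknotted surface. The same construction shows that the unknotting
problem for surfaces of genus $22$ in the 4-sphere is unsolvable, as
is the equivalence problem for trisections of 4-manifolds.
\end{abstract}

\section{Introduction}

The braid group $\Braid{2n}$ acts transitively on the trivial
$n$-string tangles in $\R^3_+$ with given end points. The stabiliser
of the standard tangle is the Hilden group $\Hilden{2n}$, and its
intersection with the pure braid group $\PureBraid{2n}$ is the pure
Hilden group $\PureHilden{2n}$. Gluing two trivial tangles together
gives a plat. Pairs of tangles, up to applying one braid to both,
correspond to double cosets of $\Hilden{2n}$, and
Birman~\cite{Birman} proved that links correspond to these double
cosets up to stabilisation.

This turns the classification of links into a problem about cosets,
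and is a reason to want to compute with these groups. Following work
of Hilden~\cite{Hilden}, presentations for $\Hilden{2n}$ were found
by Tawn~\cite{Tawn1} and Brendle--Hatcher~\cite{BrendleHatcher}, and
one for $\PureHilden{2n}$ by Tawn~\cite{Tawn2}. Membership of
$\Hilden{2n}$ is decidable~\cite{TawnThesis}. So is membership of the
double coset of the standard plat for the unknot, by the theorems of
Haken~\cite{Haken} and Otal~\cite{Otal}.

Meier--Zupan~\cite{MeierZupan} extended the use of plats to knotted
surfaces by using three tangles. A \emph{tri-plane diagram} with $n$
bridges is a triple $(T_1,T_2,T_3)$ of trivial $n$-string tangles, any
two of which glue to give an unlink. Two triples are
\emph{equivalent} if a single braid takes one to the other. A
tri-plane diagram determines a closed surface in $S^4$, and also a
trisection~\cite{GayKirby} of the double branched cover of this
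surface.

In this paper we will show that, with three tangles, even the
recognition of one diagram of an unknotted surface is impossible.

\begin{theorem}\label{main}
There is an integer $n$ and an $n$-bridge tri-plane diagram
$D=(T_1,T_2,T_3)$ of the unknotted orientable surface of genus $22$
such that no algorithm solves any of the following problems.
\begin{enumerate}[(1)]
\item Given $\beta\in\PureBraid{2n}$ such that $(T_1,\beta T_2,T_3)$
  is a tri-plane diagram, decide whether it is equivalent to $D$. In
  other words, if $H_i$ is the stabiliser of $T_i$, decide whether
  \[ \beta\in(H_1\cap H_3)\,H_2 . \]
  The same holds with each $H_i$ replaced by $H_i\cap\PureBraid{2n}$.
\item Given an $n$-bridge tri-plane diagram of a connected orientable
  surface of genus $22$, decide whether the surface is unknotted.
  This holds both smoothly and topologically.
\item Given a trisection diagram of genus $n-1$, decide whether its
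  trisection is diffeomorphic to the trisection of
  $\#_{22}\,S^2\times S^2$ that covers $D$.
\end{enumerate}
\end{theorem}

Each $H_i$ is a conjugate of the Hilden group, and $H_1\cap H_3$ is
the Goeritz group of a plat for an unlink, as studied in~\cite{HIKK}.
Both factors in (1) have solvable membership problem, but their
product does not.

Markov~\cite{Markov} showed that some 4-manifolds cannot be
recognised; see Kegel--Li--Ren~\cite{KLR} for recent work.
Nabutovsky--Weinberger~\cite{NW} showed that the unknotted $k$-sphere
in $S^{k+2}$ cannot be recognised when $k\geq3$.
Gonz\'alez-Acu\~na--Gordon--Simon~\cite{GGS} proved many
unsolvability results for the groups of such knots and of knotted
surfaces. Part (2), which we have not found in the literature, is
close to this work. Its proof combines a construction in the style of
Adian and Rabin~\cite{Rabin} with Markov's device of adding a spare
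handle.

Parts (1) and (3) do not follow formally from unsolvability of the
isotopy or diffeomorphism problem, because diagrams of the same
surface need only be equivalent after stabilisation. The main point
is to carry out arbitrarily long derivations in a group without ever
adding a string. Our method does not apply to 2-spheres, and it does
not settle the double coset problem for two tangles.

Section~\ref{method} recalls what we need about diagrams and handles.
Section~\ref{surface} lists the properties of a surface $F$ on which
the proof is based. In Section~\ref{chain} we add a handle to a
diagram of $F$ using eight new strings, and in Section~\ref{moves} we
show that the resulting diagram depends only on an element of the
group of $F$. The theorem is deduced in Section~\ref{proof}. We
finish by constructing $F$ in Section~\ref{construction}.

\section{The method}\label{method}

We work smoothly. The group of a surface in $S^4$ is the fundamental
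group of its complement.

We first summarise the results of \cite{MeierZupan} that we use.
Divide $S^4$ into three 4-balls, called sectors, which meet in pairs
along 3-balls $B_1,B_2,B_3$ with common boundary
$\R^2\cup\{\infty\}$. Every closed surface can be isotoped to meet
each $B_i$ in a trivial tangle $T_i$ and each sector in a trivial
(that is, boundary parallel) system of discs. The $T_i$ then form a
tri-plane diagram. Every tri-plane diagram arises in this way, and
its equivalence class determines the surface up to isotopy. The
double branched cover inherits a trisection of genus $n-1$, and
equivalent diagrams give diffeomorphic trisections.

A trivial tangle is obtained by pushing a system of disjoint arcs in
$\R^2$, called \emph{shadows}, into $\R^3_+$. Let $\pi$ be the
fundamental group of the plane minus the end points, and let $N_i$ be
the normal closure of the loops around the shadows of $T_i$. By van
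Kampen's theorem the group of the surface is $\pi/N_1N_2N_3$.

All the elements of Hilden groups that we need come from the
following observation.

\begin{lemma}\label{carry}
Suppose that a disc $E\subset\R^2$ contains some of the shadows of
$T$ and misses the others. Any braid obtained by carrying $E$ around
a loop that misses the end points outside $E$ fixes $T$.
\end{lemma}

\begin{proof}
Shrink $E$, with the arcs above it, into a very small half ball. The
rest of $T$ meets a thin layer above $\R^2$ in vertical segments, and
the half ball can be carried around the loop inside this layer.
\end{proof}

Next we recall some facts about attaching 1-handles (tubes) to an
oriented surface. All our handles respect orientations. The following
are due to Hosokawa--Kawauchi~\cite{HK} and Boyle~\cite{Boyle}.
\begin{enumerate}[(H1)]
\item Up to isotopy the new surface depends only on the homotopy
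  class of the core of the handle, where the ends may move on the
  surface.
\item The new group is obtained by equating the meridians at the two
  ends of the core.
\item If the surface is connected with group $\Z$, then any two
  handles give isotopic surfaces. If it is unknotted, so is the
  result.
\end{enumerate}

Suppose that every relation of a finite presentation has the form
$g=ug'u^{-1}$, where $g,g'$ are generators and $u$ is a word. Take a
trivial link with one 2-sphere for each generator. For each relation
attach a handle from the sphere of $g$ to the sphere of $g'$ along
$u$. By (H2) the resulting \emph{ribbon surface} has the given group,
with the generators as meridians~\cite{Yajima}. The handles can be
attached in any order, so (H1) gives the following.
\begin{enumerate}[(H4)]
\item The ribbon surface is unchanged if, in one relation, $u$ is
  replaced by a word that is equal to $g^ku$ modulo the other
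  relations, for some $k$.
\end{enumerate}

\section{The surface}\label{surface}

Borisov~\cite{Borisov} found a group with twelve relators and
unsolvable word problem. By Higman--Neumann--Neumann~\cite{HNN} it
embeds in a two-generator group with the same number of relators. So
we may fix a group
\[ Q=\langle s_1,s_2\mid r_1,\ldots,r_{12}\rangle \]
with unsolvable word problem.

In Section~\ref{construction} we will construct a ribbon surface $F$
with two components. Its group $G$ has generators $m$ and $a$, among
others, which are meridians of different components. For a word $w$
in the generators of $G$, let $F_w$ be the surface obtained by adding
the handle for the relation $a=wmw^{-1}$. We will also give an
explicit rule that assigns such a word $w(v)$ to each word $v$ in
$s_1,s_2$. These have the following properties.
\begin{enumerate}[(A)]
\item Each $F_w$ is connected and orientable, of genus $22$.
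\item The surface $F_1$, given by the empty word, is unknotted.
\item If $v=1$ in $Q$ then $w(v)=1$ in $G$.
\item If $v\neq1$ in $Q$ then the group of $F_{w(v)}$ has an infinite
  quotient in which the meridians have order two.
\end{enumerate}
Until then we assume that $F$ is given.

\section{The chain}\label{chain}

Fix a tri-plane diagram $(T_1',T_2',T_3')$ for $F$, and fix shadows
for each of its tangles. We may assume that the end points and the
shadows lie in the open upper half plane $O$. From now on $\pi$ and
$N_i$ refer to this diagram, so that $G=\pi/N_1N_2N_3$.

The orientation of $F$ gives each end point a sign, and every shadow
joins points of opposite sign. Choose a positive point $p$ on the
component with meridian $m$, and a negative point $q$ on the other
component.

On a horizontal line below $O$ choose four short disjoint intervals
$J_0,J_1,J_2,J_3$, numbered from left to right. We call these the
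\emph{joints}. Their ends are eight new end points, negative on the
left and positive on the right. Let $2n$ be the new total number of
end points. Let $T_i^0$ be the tangle obtained by adding the four
joints to the shadows of $T_i'$.

We connect $p$ to $q$ by a chain
\[ \delta_0,\ J_0,\ \delta_1,\ J_1,\ \delta_2,\ J_2,\ \delta_3,\
   J_3,\ \delta_4 . \]
For $i=1,2,3$ the arc $\delta_i$ is the interval between $J_{i-1}$
and $J_i$. The arc $\delta_0$ runs from $p$ to the left end of $J_0$,
and its interior misses $\delta_3$ and the shadows of $T_3^0$. The
arc $\delta_4$ runs from the right end of $J_3$ to $q$, and its
interior misses $\delta_1$ and the shadows of $T_1^0$. These arcs
exist because shadows do not separate the plane.

Suppose that an arc $\delta$ joins the ends of two shadows $s,s'$ and
otherwise misses all the shadows. We can replace $s$ and $s'$ by
$\delta$ together with an arc that runs alongside
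$s\cup\delta\cup s'$ and joins their other two ends. The new trivial
tangle is obtained from the old one by surgery on a band just above
$\delta$. We call this \emph{banding along} $\delta$.

\begin{definition}
Indices of tangles are taken modulo $3$. Let $U_i$ be the result of
banding $T_i^0$ along every $\delta_k$ with $k\equiv i \pmod 3$.
\end{definition}

So $U_1$ uses $\delta_1$ and $\delta_4$, $U_2$ uses $\delta_2$, and
$U_3$ uses $\delta_0$ and $\delta_3$. Each joint meets only two of
the $\delta_k$. This gives the key property of the chain:
\begin{equation}\label{free}
  J_k \text{ is one of the shadows of } U_{k+2}.
\end{equation}

For $u\in\pi$, let $u^{(k)}$ be the pure braid in which $J_k$ travels
straight up into $O$, around $u$, and back. The joint is kept very
short and horizontal throughout. We compose loops in the order that
makes $u\mapsto u^{(k)}$ a homomorphism. Let
\[ D(u)=(U_1,\ u^{(2)}U_2,\ U_3). \]

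\begin{proposition}\label{tube}
Each $D(u)$ is a tri-plane diagram. Its surface is obtained from $F$
by attaching one handle, whose core is the chain with the loop $u$
inserted at $J_2$.
\end{proposition}

The direction in which $u$ is traversed is fixed by our conventions
and will not matter. Handles attached to bridge trisections also
appear in \cite{JMMZ}.

\begin{proof}
The diagram $(T_1^0,T_2^0,T_3^0)$ describes the union of $F$ with four
small spheres, one at each joint, which bound disjoint small balls.
By Lemma~\ref{carry} the braid $u^{(2)}$ fixes $T_2^0$. So
$u^{(2)}U_2$ is also obtained from $T_2^0$ by surgery on a band,
namely the band over $\delta_2$ with one end dragged around $u$. Thus
$D(u)$ is obtained using five bands, which meet the small balls only
at their ends.

If $b\subset B_i$ is one of these bands, then its product with a
short interval transverse to $B_i$ is a 1-handle. Attach these five
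handles. They respect orientations, because each $\delta_k$ joins
points of opposite sign. The new surface meets the $B_i$ in the
tangles of $D(u)$.

Now consider a sector. It is adjacent to two of the $B_i$. Its disc
system is changed by boundary connected sums along the bands in those
two balls, pushed into the sector. So we use the chain with every
third $\delta_k$ removed. What remains consists of paths of joints,
each attached to $F$ at no more than one end. The small disc at a
free end of such a path can be shrunk back along its band, and we can
repeat this. The new disc system is therefore isotopic to that of
$F$, possibly with one small trivial disc added. So it is trivial,
and its boundary is an unlink.

This shows that $D(u)$ is a tri-plane diagram for the new surface.
The five handles and the four small balls together form a single
handle with the stated core.
\end{proof}

\section{Moving the joints}\label{moves}

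We write $\sim$ for equivalence of triples by a pure braid. The aim
of this section is to prove the following.

\begin{proposition}\label{invariance}
If $u$ and $u'$ have the same image in $G$ then $D(u)\sim D(u')$.
\end{proposition}

The idea is that the loop $u$ can be stored in any one of
$\delta_1,\delta_2,\delta_3$, and that while it is stored in
$\delta_i$ we can use the relations coming from $T_i'$.

Fix $i\in\{1,2,3\}$. Enlarge $O$ to a disc $O_i$ by adding a
rectangle which hangs down to contain
$J_{i-1}\cup\delta_i\cup J_i$ and misses the other joints. Let $P_i$
be the pure braid group of two points in $O_i$ minus the end points
of $T_i'$. Replacing the two points by the horizontal intervals
$J_{i-1}$ and $J_i$ maps $P_i$ to $\PureBraid{2n}$. Recording the two
paths separately gives a homomorphism
\[ \epsilon\colon P_i\longrightarrow\pi\times\pi . \]
We regard $u^{(i-1)}$ and $u^{(i)}$ as elements of $P_i$, with images
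$(u,1)$ and $(1,u)$.

For $\beta\in P_i$, let $D_i[\beta]$ be the triple $(U_1,U_2,U_3)$
with $U_i$ replaced by $\beta U_i$. Let $N_i^-$ be the normal closure
in $\pi$ of the loops around those shadows of $T_i'$ that are still
shadows of $U_i$. So $N_2^-=N_2$, while for $i=1$ and $i=3$ one
shadow is left out.

\begin{lemma}\label{local}
If $\epsilon(\beta)=(u,u')$ then, up to $\sim$, the triple
$D_i[\beta]$ depends only on the image of $u'u^{-1}$ in $\pi/N_i^-$.
\end{lemma}

\begin{proof}
First let $\rho\in\ker\epsilon$. The path of $J_i$ is null-homotopic,
so by the Fadell--Neuwirth exact sequence $\rho$ can be represented
by a motion of $J_{i-1}$ alone. By \eqref{free} and Lemma~\ref{carry}
it fixes $U_{i+1}$. In the same way $\rho$ can be represented by a
motion of $J_i$ alone, so it fixes $U_{i+2}$. Applying $\rho$ to all
three tangles gives
\begin{equation}\label{kernel}
  D_i[\beta]\sim D_i[\rho\beta].
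\end{equation}

Now let $S$ be the stabiliser of $U_i$ in $P_i$. A small disc around
$J_{i-1}\cup\delta_i\cup J_i$ contains two shadows of $U_i$ and
misses the others. Carrying it by translations around any $g\in\pi$
shows that $(g,g)\in\epsilon(S)$.

Let $s$ be a shadow of both $T_i'$ and $U_i$. Join $J_{i-1}$ to $s$
by an embedded arc in $O_i$ whose interior misses $s$, the joints and
the end points. Consider the braid in which $J_{i-1}$ runs along this
arc, around $s$, and back. It is also the braid obtained by carrying
a neighbourhood of $s$ around $J_{i-1}$, with a suitable framing. So
it lies in $S$ by Lemma~\ref{carry}. Hence $(r,1)\in\epsilon(S)$ for
some loop $r$ around $s$.

Conjugating these elements by the diagonal, we see that $\epsilon(S)$
contains every pair $(g,g')$ with $g\equiv g'$ modulo $N_i^-$. So if
$\beta$ and $\beta'$ give the same element of $\pi/N_i^-$, then
$\beta'=\rho\beta\gamma$ for some $\rho\in\ker\epsilon$ and
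$\gamma\in S$. The lemma follows from \eqref{kernel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{invariance}]
Write $D_i(u)=D_i[u^{(i)}]$, so that $D(u)=D_2(u)$. For $i=2,3$,
Lemma~\ref{local} gives
\[ D_i(u)\sim D_i\bigl[(u^{-1})^{(i-1)}\bigr]. \]
Apply $u^{(i-1)}$ to all three tangles on the right hand side. This
restores $U_i$, fixes $U_{i+1}$ by \eqref{free} and
Lemma~\ref{carry}, and changes $U_{i-1}$ to $u^{(i-1)}U_{i-1}$. So
\[ D_1(u)\sim D_2(u)\sim D_3(u). \]
By Lemma~\ref{local} again, this common class is unchanged when $u$
is multiplied by an element of any $N_i^-$.

It remains to check that $N_1^-N_2^-N_3^-=N_1N_2N_3$. For each $i$,
the loop around all the end points of $T_i'$ is a product of
conjugates of the loops around its shadows, each used once. So this
loop lies in $N_2=N_2^-$, and together with $N_i^-$ it normally
generates $N_i$.
\end{proof}

\section{Proof of the theorem}\label{proof}

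By Proposition~\ref{tube} and (H1), there are fixed $g_1,g_2\in G$
and a fixed sign such that $D(u)$ is a diagram for $F_w$ whenever
\[ w=g_1\,u^{\pm1}\,g_2\quad\text{in } G. \]
Choose preimages in $\pi$ of $g_1$, $g_2$ and the generators of $G$.
By substitution we can then compute, from any word $w$, an element
$u(w)\in\pi$ that satisfies this equation. Put
\[ D=(T_1,T_2,T_3)=D(u(1)),\qquad
   \beta_v=\bigl(u(w(v))\,u(1)^{-1}\bigr)^{(2)} . \]
Then $\beta_v$ is a pure braid which can be computed from $v$, and
\[ D_v=(T_1,\beta_vT_2,T_3) \]
is a tri-plane diagram for $F_{w(v)}$. By (A) this surface is
connected and orientable of genus $22$. By (B) the surface of $D$ is
unknotted, so its double branched cover is $\#_{22}\,S^2\times S^2$.

Suppose that $v=1$ in $Q$. By (C), $u(w(v))$ and $u(1)$ have the same
image in $G$. So Proposition~\ref{invariance} gives a pure braid
$\gamma$ with $D_v=\gamma D$. Thus $\gamma\in H_1\cap H_3$ and
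$\gamma^{-1}\beta_v\in H_2$, and both of these braids are pure. The
surface of $D_v$ is smoothly unknotted, and the trisection covering
$D_v$ is diffeomorphic to the one covering $D$.

Suppose that $v\neq1$ in $Q$. By (D) the group of the surface of
$D_v$ is not cyclic. So the surface is not unknotted, even
topologically, and $D_v$ is not equivalent to $D$. Killing the
squares of the meridians leaves an infinite group. The fundamental
group of the double branched cover has index two in this group, so
the cover is not $\#_{22}\,S^2\times S^2$.

A trisection diagram for the cover can be computed from $D_v$ by
lifting the shadows. So an algorithm for any of the problems in
Theorem~\ref{main} would solve the word problem in $Q$. \qed

\section{Construction and properties of $F$}\label{construction}

We still have to define $F$ and $w(v)$ and to verify (A)--(D). There
are twelve generators,
\[ x_1,\ldots,x_7,\quad y_1,y_2,y_3,\quad m,\quad a . \]
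We use the abbreviations
\begin{gather*}
 s_1=x_1x_2,\qquad s_2=x_1x_3,\qquad s_1'=x_4x_5,\qquad s_2'=x_4x_6,\\
 \sigma=am^{-1},\qquad \tau=y_1y_2^{-1}.
\end{gather*}
In this way the $r_k$, and any word $v$ in $s_1,s_2$, become words in
$x_1,x_2,x_3$. Let
\[ Y=\{s_1s_1',\ s_2s_2',\ r_1,\ldots,r_{12}\}. \]
These are Mihailova's generators for a fibre product over
$Q$~\cite{Mihailova}. Define $z_j$ and $z_j'$ by the following table.
\[
\begin{array}{c|ccccc}
 j    & 0,\ 1 & 2 & 3 & 4,\ldots,9 & 10 \\ \hline
 z_j  & x_1 & x_1 & x_1 & x_{j-2} & x_1mx_1^{-1} \\
 z_j' & y_3 & y_3y_1y_3^{-1} & y_3y_2y_3^{-1} & y_3 & y_3
\end{array}
\]
Let $F$ be the ribbon surface for the following relations.
\begin{align}
 x_i&=s_k'\,x_i\,(s_k')^{-1} && i=1,2,3,\quad k=1,2 \tag{R1}\label{R1}\\
 x_7&=h\,x_7\,h^{-1} && h\in Y \tag{R2}\label{R2}\\
 \sigma^jz_j\sigma^{-j}&=\tau^jz_j'\tau^{-j} && 0\leq j\leq10
      \tag{R3}\label{R3}\\
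 m&=m \tag{R4}\label{R4}
\end{align}
Each relation in \eqref{R3} equates conjugates of two generators, so
it can be written in the required form. The relation \eqref{R4} is
the spare handle. Finally, let
\[ w(v)=x_7\,v\,x_7^{-1}v^{-1}. \]

The handles for \eqref{R3} connect all the spheres except that of
$a$. So $F$ has two components and $F_w$ is connected. It is built
from $12$ spheres and $6+14+11+1+1=33$ handles, so its genus is $22$.
This is property (A).

\begin{proposition}
The surface $F_1$ is unknotted, i.e.\ property (B) holds.
\end{proposition}

\begin{proof}
The extra relation is $a=m$, so $\sigma=1$. The cases $j=0,1$ of
\eqref{R3} show that $x_1=y_3$ and that $\tau$ commutes with $y_3$.
The cases $j=2,3$ then give $y_1=y_2=y_3$, and the remaining cases
show that all the generators are equal. So $F_1$ without the handle
for \eqref{R4} is connected and has group $\Z$. By (H3) we may
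replace \eqref{R4} by the relation $y_1=y_2$.

Now $\sigma=\tau=1$ follows from relations other than \eqref{R3}. By
(H4) we may replace the relations \eqref{R3}, one at a time, by
$z_j=z_j'$. The case $j=0$ is $x_1=y_3$. Using this and (H4), we may
replace the case $j=2$ by $x_1=y_1$ and the case $j=10$ by $y_3=m$.
We now have the eleven relations
\[ a=m,\quad y_3=m,\quad x_1=y_1,\quad y_1=y_2,\quad
   x_i=y_3\ \ (1\leq i\leq7). \]
Their handles join the twelve spheres in a tree, along empty words,
and so give an unknotted sphere. By (H3) the surface stays unknotted
as the other handles are attached.
\end{proof}

\begin{proposition}
If $v=1$ in $Q$ then $w(v)=1$ in $G$, i.e.\ property (C) holds.
\end{proposition}

\begin{proof}
By \eqref{R1}, $s_1'$ and $s_2'$ commute with $s_1$ and $s_2$. So
conjugating $r_k$ by a word in $s_1,s_2$ has the same effect as
conjugating it by the same word in $s_1s_1',s_2s_2'$. The word $v$ is
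a product of such conjugates and their inverses. So it lies in the
subgroup generated by $Y$, and by \eqref{R2} it commutes with $x_7$.
\end{proof}

\begin{proposition}
If $v\neq1$ in $Q$ then the group of $F_{w(v)}$ has an infinite
quotient in which the meridians have order two, i.e.\ property (D)
holds.
\end{proposition}

\begin{proof}
In this proof all the generators are involutions. Let
\[ W=\bigl(\langle x_1\rangle*\langle x_2\rangle*\langle x_3\rangle\bigr)
   \times
   \bigl(\langle x_4\rangle*\langle x_5\rangle*\langle x_6\rangle\bigr). \]
The elements $s_1,s_2$ freely generate a subgroup of the first
factor, and $s_1',s_2'$ freely generate a subgroup of the second. Let
$M\leq W$ be generated by $Y$. Every element of $M$ is a pair of
words that represent the same element of $Q$, so $v\notin M$. Hence
$w=w(v)$ is non-trivial in the amalgam
\[ A=W*_M\bigl(M\times\langle x_7\rangle\bigr). \]
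The relations \eqref{R1} and \eqref{R2} hold in $A$. There is a
homomorphism $A\to\Z/2$ which is non-trivial on every $x_i$, so we
can speak of odd and even elements of $A$. The element $w$ is even.

Now let
\[ B=A*\langle m\rangle,\qquad
   C=\langle y_1\rangle*\langle y_2\rangle*\langle y_3\rangle, \]
and put $a=wmw^{-1}\in B$. We claim that the eleven involutions
$\sigma^jz_j\sigma^{-j}$ generate a subgroup of $B$ which is their
free product. A non-empty reduced word in them has the form
\[ \sigma^{j_1}\,z_{j_1}\,\sigma^{j_2-j_1}\,z_{j_2}\cdots
   z_{j_l}\,\sigma^{-j_l}, \]
where consecutive indices are distinct. A non-zero power of
$\sigma=wmw^{-1}m$ is a reduced word in $A*\langle m\rangle$ that
contains $m$, and its syllables from $A$ are $w^{\pm1}$. Each $z_j$
begins and ends with an odd syllable from $A$. When we multiply out,
each odd syllable absorbs at most two neighbouring even syllables. It
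remains odd, and so is non-trivial. No other reduction takes place,
which proves the claim.

The eleven involutions $\tau^jz_j'\tau^{-j}$ likewise generate their
free product in $C$. Indeed $\tau$ has infinite order in
$\langle y_1,y_2\rangle$ and each $z_j'$ begins and ends with $y_3$,
so the corresponding product is already reduced in
$\langle y_1,y_2\rangle*\langle y_3\rangle$.

We can therefore amalgamate $B$ and $C$ along these two subgroups, so
that \eqref{R3} holds. The amalgam contains $B$, so it is infinite.
It is generated by the twelve involutions, and they satisfy
\eqref{R1}--\eqref{R4} and $a=wmw^{-1}$. So it is the required
quotient.
\end{proof}

\end{document}
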